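\documentclass[a4paper,oneside]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[british]{babel}
\usepackage{geometry}

\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\Gamma}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\II}{I\!I}
\DeclareMathOperator{\Teich}{Teich}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Card}{Card}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\newcommand{\Tbar}{\overline{\Teich}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{TheoremNoCount}{Theorem}
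\newtheorem*{CorNoCount}{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Sharp isolation of the critical exponent of globally hyperbolic maximal compact AdS 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate how far the critical exponent of a globally hyperbolic maximal compact (GHMC) anti-de Sitter $3$-manifold lies from its maximal value $1$. The difference is comparable, with constants independent of the genus, to the lowest eigenvalue of a Schr\"odinger operator on the maximal surface. We then bound it from both sides by the squared Weil--Petersson distance from the Mess parameters to the pairs of noded surfaces having a common component. Both bounds have the optimal order in the distance and in the genus. In particular we characterise all sequences whose exponent tends to $1$, which removes the thickness hypothesis from O.~Glorieux's isolation theorem.
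\end{abstract}

\section{Introduction}

The critical exponent of a convex cocompact hyperbolic manifold measures the growth of its closed geodesics. When it is large, it is determined by the bottom of the spectrum of the Laplacian \cite{Sullivan}. Small eigenvalues, in turn, are governed by short separating hypersurfaces, and on surfaces this relation is known up to bounded factors \cite{SWY,WuXue}. In this article we establish a similar chain of relations for globally hyperbolic anti-de Sitter manifolds, and we use it to decide exactly when their critical exponent is almost maximal.

\subsection{Globally hyperbolic maximal compact anti-de Sitter manifolds}

Let $S$ be a closed oriented surface of genus $g\geq 2$ and $\G=\pi_1(S)$. By G.~Mess \cite{Mess}, the holonomy of a GHMC AdS manifold $M\simeq S\times\R$ is a pair $(\rho_L,\rho_R)$ of Fuchsian representations of $\G$, and the corresponding surfaces $(S_L,S_R)\in\Teich(S)^2$ parametrize these manifolds. O.~Glorieux \cite{Glorieux} showed that each non-trivial free homotopy class $\gamma$ contains one closed geodesic of $M$, of length $\ell_M(\gamma)=\frac12(\ell_L(\gamma)+\ell_R(\gamma))$. The \emph{critical exponent} is
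$$\delta(M)=\limsup_{T\to\infty}\frac1T\log\Card\{\gamma\,|\,\ell_M(\gamma)\leq T\}.$$
It is denoted by $\delta_{Lor}(M)=2\delta(S_L,S_R)$ in \cite{Glorieux}. We write $\sys(M)$ for the minimum of $\ell_M$, and $d_{Th}(S_L,S_R)=\sup_\gamma|\log(\ell_R(\gamma)/\ell_L(\gamma))|$ for the symmetrized Thurston distance.

\subsection{Rigidity and isolation of the critical exponent}

C.~Bishop and T.~Steger \cite{BishopSteger} proved that $\delta(M)\leq1$, with equality only when $S_L=S_R$. This rigidity has since received a Lorentzian proof \cite{GM} and has been extended to other groups \cite{CTT,MV,Yao}. The case of near equality is the subject of the main theorem of \cite{Glorieux}, an analogue of a result of A.~Sanders \cite{Sanders} for quasi-Fuchsian manifolds.

\begin{TheoremNoCount}[\cite{Glorieux}]
Fix $S$, and let $M_n$ have parameters $(S_n,S_n')$. If the systole of $S_n$ is bounded below, then $\delta(M_n)\to1$ if and only if $d_{Th}(S_n,S_n')\to0$.
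\end{TheoremNoCount}

The proof gives no rate. The same paper shows by a pinching example that the hypothesis cannot simply be dropped, and notes that it is stronger than a lower bound on $\sys(M_n)$. Infinitesimally, along the diagonal of $\Teich(S)^2$, growth rates of this kind are related to the Weil--Petersson metric \cite{PollicottSharp}. At the other extreme, A.~Tamburelli \cite{Tamburelli} proved that $\delta\to0$ along rays of quadratic differentials. He also asked for coarse estimates of $\delta$ in terms of the Mess parameters, for example through the Weil--Petersson distance, like those known for the volume \cite{BST}.

\subsection{Statement of results}

Throughout the paper, $c$ and $C$ are positive \emph{universal} constants, which may change from line to line. They never depend on the genus.

By a \emph{subsurface} $W$ we mean a non-empty union of components of the complement of a multicurve, up to isotopy. The multicurve may be empty, so $W=S$ is allowed. Let $\Tbar(S)$ be the space of marked noded surfaces, which is the completion of $\Teich(S)$ for the Weil--Petersson distance $d_{WP}$. Two of its points \emph{agree on $W$} if each component of $W$ is a component of both, with the same marked hyperbolic metric. Set
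$$d_W(M)=\inf\{d_{WP}(S_L,X)+d_{WP}(S_R,Y)\,|\,X,Y\in\Tbar(S)\text{ agree on }W\},\qquad D(M)=\inf_W d_W(M).$$
For instance $d_S(M)=d_{WP}(S_L,S_R)$. Our main result has no hypothesis on $M$.

\begin{TheoremNoCount}[Theorem \ref{th:isolation}]
Every GHMC AdS manifold satisfies
$$c\,\inf_W\frac{\min\{1,d_W(M)^2\}}{|\chi(W)|^2}\ \leq\ 1-\delta(M)\ \leq\ C\,\inf_W\frac{d_W(M)^2}{|\chi(W)|}.$$
In particular $\ c\,g^{-2}\min\{1,D(M)^2\}\leq 1-\delta(M)\leq C\,D(M)^2$.
\end{TheoremNoCount}

Each of these four inequalities is attained, up to a universal factor, in every genus (Sections \ref{ss:example} and \ref{ss:sharp}). When the deficit $1-\delta(M)$ is small compared with the systole, only $W=S$ matters.

\begin{TheoremNoCount}[Theorem \ref{th:diagonal}]
Let $s=\min\{1,\sys(M)\}$. If $1-\delta(M)\leq c\,s/g^2$, then
$$c\,\frac{d_{WP}(S_L,S_R)^2}{g}\leq1-\delta(M)\leq C\,\frac{d_{WP}(S_L,S_R)^2}{g},\qquad d_{Th}(S_L,S_R)^2\leq C\,\frac{g\,(1-\delta(M))}{s}.$$
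\end{TheoremNoCount}

The order $s/g^2$ of the threshold is also optimal. For sequences we obtain the following.

\begin{CorNoCount}[Corollary \ref{cor:sequences}]
Fix $S$. For an arbitrary sequence, $\delta(M_n)\to1$ if and only if $D(M_n)\to0$. If $\sys(M_n)$ is bounded below, this is equivalent to $d_{Th}(S_n,S_n')\to0$.
\end{CorNoCount}

Since both bounds of the main theorem are attained, the gap between $|\chi(W)|$ and $|\chi(W)|^2$ cannot be closed. It disappears if one uses eigenvalues in place of distances. Let $\Sigma$ be the maximal surface of $M$, with principal curvatures $\pm\kappa$, and let $\lambda_\Sigma$ be the lowest eigenvalue of $-\Delta+\kappa^2$ on $\Sigma$. Let also
\begin{equation}\label{eq:defE}
\En(M)=\inf_{F,\psi}\frac{\int_{S_L}\big(|\nabla\psi|^2+|\bar\partial F|^2\psi^2\big)\,dA}{\int_{S_L}\psi^2\,dA}.
\end{equation}
Here $F:S_L\to S_R$ ranges over the smooth maps homotopic to the change of marking, $|\bar\partial F|$ is the operator norm of the antilinear part of $dF$, and $\psi$ ranges over the non-zero Lipschitz functions.

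\begin{TheoremNoCount}[Theorem \ref{th:spectral}]
The three numbers $1-\delta(M)$, $\lambda_\Sigma$ and $\En(M)$ are comparable with universal constants.
\end{TheoremNoCount}

All these estimates hold up to bounded factors. We do not determine the best constants. The table compares the results with those of \cite{Glorieux}.

\begin{center}
\begin{tabular}{|l|c|c|}
\hline
 & \cite{Glorieux} & This article\\
\hline
Criterion for $\delta\to1$ & $S_L$ or $S_R$ thick & all sequences\\
Hypothesis giving $d_{Th}\to0$ & $\delta\to1$, $S_L$ or $S_R$ thick & $1-\delta=o(\min\{1,\sys M\})$\\
Rate & none & quadratic, two-sided\\
Dependence on the genus & none given & optimal\\
\hline
\end{tabular}
\end{center}

\paragraph{Sketch of proof of Theorem \ref{th:isolation}.}
We average explicit functions and forms against a Patterson--Sullivan density. This idea goes back to the work of Patterson and Sullivan, and to integral formulas for the entropy such as \cite{LW}. On the maximal surface, a suitable combination of two functions of the position and the normal is a subsolution of a Schr\"odinger equation, and this gives $\lambda_\Sigma\leq20(1-\delta)$. In the other direction, Stokes' formula gives $1-\delta\leq8\En$.

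A short Weil--Petersson path to a pair agreeing on $W$ provides a test pair $(F,\psi)$, whence the upper bound. For the lower bound, a level set of the first eigenfunction bounds a subsurface with short boundary on which $\kappa$ is small. We make the two metrics equal there and then pinch the boundary. The factor $g^{-2}$, and the chain of surfaces showing that it is optimal, have the same origin as in the estimate of Y.~Wu and Y.~Xue \cite{WuXue} for the first eigenvalue of the Laplacian.

\bigskip
Section \ref{s:max} constructs the subsolution, and Section \ref{s:spectral} proves the spectral estimate. Section \ref{s:background} contains the facts we need about collars and the Weil--Petersson metric, and the example of the chain. The isolation theorems are proved in Section \ref{s:isolation}.

\section{From the critical exponent to the maximal surface}\label{s:max}

We fix $M$ and write $\delta=\delta(M)\in(0,1]$. The aim of this section is Proposition \ref{pr:sub}.

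\subsection{The conformal density}

The boundary $\partial\G$ is identified with $\partial\Hyp^2=\R\mathbb{P}^1$ through $\rho_L$ and through $\rho_R$. We write these maps as $\xi\mapsto[u_L(\xi)]$ and $\xi\mapsto[u_R(\xi)]$, with unit vectors $u_L,u_R\in\R^2$. For $u\in\R^2\setminus\{0\}$ and $A\in\SL_2(\R)$, the formula $b_u(A\cdot i)=2\log\|A^{-1}u\|$ defines a Busemann function centred at $[u]$. It satisfies $b_{Au}(Ay)=b_u(y)$ and $b_{tu}=b_u+2\log|t|$.

The number $\delta$ is also the growth rate of an orbit in $\Hyp^2\times\Hyp^2$ for the mean of the two distances \cite[Section 3]{Glorieux}. Patterson's construction (see \cite{Burger,GM}) therefore gives a probability measure $\mu$ on $\partial\G$ such that the measures
\begin{equation}\label{eq:PS}
d\mu_{y,y'}(\xi)=\exp\Big(-\frac\delta2\big(b_{u_L(\xi)}(y)+b_{u_R(\xi)}(y')\big)\Big)\,d\mu(\xi)
\end{equation}
satisfy $\gamma_*\mu_{y,y'}=\mu_{\rho_L(\gamma)y,\rho_R(\gamma)y'}$ for all $\gamma\in\G$ and $y,y'\in\Hyp^2$.

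\subsection{The maximal surface}

We view anti-de Sitter space as the quadric $\langle x,x\rangle=-1$ in $\R^{2,2}=\R^2\otimes\R^2$, modulo $\pm1$, with $\G$ acting by $\rho_L\otimes\rho_R$. The limit curve consists of the null lines spanned by $\nu(\xi)=u_L(\xi)\otimes u_R(\xi)$. We use the following facts from \cite{Mess,BBZ,KS}.

The manifold $M$ contains a unique closed spacelike surface $\Sigma$ of zero mean curvature, which we identify with $S$. Its universal cover $\widetilde\Sigma$ embeds in the quadric, and $\langle x,\nu(\xi)\rangle\neq0$ for all $x\in\widetilde\Sigma$ and $\xi\in\partial\G$. Let $I$ be the induced metric, $J$ its rotation by $\pi/2$, $N$ a unit normal, $B=dN$ and $\II=I(B\cdot,\cdot)$. Then $\II$ is the real part of a holomorphic quadratic differential, the eigenvalues $\pm\kappa$ of $B$ satisfy $0\leq\kappa<1$, and $I$ has curvature $\kappa^2-1$. For the appropriate choice of $N$, the hyperbolic metrics of $S_L$ and $S_R$ are
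$$h_L=I\big((1+JB)\cdot,(1+JB)\cdot\big),\qquad h_R=I\big((1-JB)\cdot,(1-JB)\cdot\big).$$

The operator $JB$ is self-adjoint with eigenvalues $\pm\kappa$. Hence $I$, $h_L$ and $h_R$ are uniformly comparable on $\{\kappa\leq1/2\}$. The identity $F_0:(S,h_L)\to(S,h_R)$ has singular values $\big(\frac{1+\kappa}{1-\kappa}\big)^{\pm1}$, so
\begin{equation}\label{eq:F0}
|\bar\partial F_0|=\frac{2\kappa}{1-\kappa^2}.
\end{equation}

We also use the standard bound
\begin{equation}\label{eq:der}
|\nabla B|_I+|\nabla^2B|_I\leq C.
\end{equation}
Indeed $\widetilde\Sigma$ has curvature in $[-1,0]$ and infinite injectivity radius, so it has harmonic charts of uniform size with uniform $C^{1,1/2}$ bounds on $I$. The bounded traceless tensor $B$ solves the Codazzi equation, which is elliptic. Interior Schauder estimates for this equation and for the Gauss equation give \eqref{eq:der}.

Finally, let $k$ be the real part of a holomorphic quadratic differential on a surface of curvature $K$, and let $|k|$ be its operator norm. Away from the zeros we have $\Delta\log|k|=2K$, and so
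\begin{equation}\label{eq:bochner}
\Delta|k|^2=4\big|\nabla|k|\big|^2+4K|k|^2.
\end{equation}

\subsection{A subsolution}

\begin{proposition}\label{pr:sub}
We have $\lambda_\Sigma\leq20(1-\delta)$.
\end{proposition}

\begin{proof}
Let $\nu$ be a non-zero vector on a line of the limit curve, with its sign chosen so that $f=-\langle x,\nu\rangle$ is positive on $\widetilde\Sigma$. Put $n=-\langle N,\nu\rangle$. From $\nabla^2x=I\,x+\II\,N$ and $dN=B$ we get $\nabla^2f=fI+n\II$ and $\nabla n=B\nabla f$, as in \cite{BS}. Since $B$ is traceless and divergence free, and $\nu$ is null,
$$\Delta f=2f,\qquad\Delta n=2\kappa^2n,\qquad|\nabla f|^2=f^2+n^2.$$
Write $z=f+in=Re^{i\theta}$ with $|\theta|<\pi/2$, and $\tau=\tan\theta=n/f$. Let $\mathcal L=\Delta+\delta(1-\delta)$. The first and third identities give
\begin{equation}\label{eq:Lf}
\mathcal Lf^{-\delta}=\delta(1+\delta)\,\tau^2f^{-\delta}.
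\end{equation}

Next let $v=\nabla f/R$, a unit vector, and $a=I(Bv,v)$, so that $|a|\leq\kappa=|Bv|$. We have
$$\nabla\log z=e^{-i\theta}(v+iBv),\qquad\Delta z=(1+\kappa^2)z+(1-\kappa^2)\bar z,$$
and therefore $\Delta\log z=1+\kappa^2-2ia\,e^{-2i\theta}$. Taking real parts,
$$\Delta\log R=1+\kappa^2-2a\sin2\theta,\qquad|\nabla\log R|^2=1-(1-\kappa^2)\sin^2\theta+a\sin2\theta.$$
Since $\kappa<1$ and $|\sin2\theta|\leq2|\tau|$, it follows that
\begin{align}
\mathcal LR^{-\delta}&=\delta R^{-\delta}\big(-\kappa^2+(2+\delta)a\sin2\theta-\delta(1-\kappa^2)\sin^2\theta\big)\notag\\
&\leq\delta R^{-\delta}\big(-\tfrac12\kappa^2+2(2+\delta)^2\tau^2\big).\label{eq:LR}
\end{align}

Set $G=f^{-\delta}-\frac1{10}R^{-\delta}$, so that $0<G\leq f^{-\delta}$. Because $0<\delta\leq1$, we have $(2+\delta)^2\leq\frac92(1+\delta)$, and $R^{-\delta}/f^{-\delta}=\cos^\delta\theta$ lies between $1-\tau^2/2$ and $1$. Thus \eqref{eq:Lf} and \eqref{eq:LR} give
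$$\mathcal LG\geq\delta f^{-\delta}\Big(\frac{1+\delta}{10}\tau^2+\frac{\kappa^2}{20}\Big(1-\frac{\tau^2}2\Big)\Big)\geq\frac\delta{20}\kappa^2G.$$

The function $G(x,\nu)$ is $\G$-invariant and homogeneous of degree $-\delta$ in $\nu$. The exponential in \eqref{eq:PS} is homogeneous of the same degree in $u_L\otimes u_R$. Their quotient is therefore a $\G$-invariant function of $(x,y,y',\xi)$, and its integral against $\mu_{y,y'}$ is
$$\Phi(x)=\int G(x,\nu(\xi))\,d\mu(\xi).$$
So $\Phi$ descends to a smooth positive function on $\Sigma$, with $\mathcal L\Phi\geq\frac\delta{20}\kappa^2\Phi$. Multiplying by $\Phi$ and integrating,
$$\frac\delta{20}\int_\Sigma\big(|\nabla\Phi|^2+\kappa^2\Phi^2\big)\leq\int_\Sigma\Big(|\nabla\Phi|^2+\frac\delta{20}\kappa^2\Phi^2\Big)\leq\delta(1-\delta)\int_\Sigma\Phi^2.\qedhere$$
\end{proof}

\section{Spectral estimate}\label{s:spectral}

\begin{theorem}\label{th:spectral}
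Every GHMC AdS manifold satisfies
$$\tfrac1{20}\lambda_\Sigma\ \leq\ 1-\delta(M)\ \leq\ 8\,\En(M)\ \leq\ C\lambda_\Sigma.$$
\end{theorem}

The first inequality is Proposition \ref{pr:sub}. We prove the other two in turn.

\subsection{Maps between the two surfaces}

\begin{proposition}\label{pr:stokes}
We have $1-\delta\leq8\,\En(M)$.
\end{proposition}

\begin{proof}
Let $F$ and $\psi$ be as in \eqref{eq:defE}, and let $\widetilde F$ be the equivariant lift of $F$. For $\xi\in\partial\G$, choose upper half-plane coordinates $w$ on $\widetilde S_L$ and $w'$ on $\widetilde S_R$ in which $\xi=\infty$. The forms
$$\omega=\frac{i\,dw}{\operatorname{Im}w}=db+i\eta,\qquad\omega'=\widetilde F^*\Big(\frac{i\,dw'}{\operatorname{Im}w'}\Big)=db'+i\eta'$$
do not depend on these choices, and they are equivariant in $\xi$. Here $b=b_{u_L(\xi)}$ and $b'=b_{u_R(\xi)}\circ\widetilde F$. Write $\omega'=p\,\omega+q\,\bar\omega$. Then $|q|=|\bar\partial F|$, and
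\begin{gather*}
d\eta=db\wedge\eta=dA,\qquad d\eta'=db'\wedge\eta'=(|p|^2-|q|^2)\,dA,\\
(db+db')\wedge(\eta+\eta')=(|1+p|^2-|q|^2)\,dA.
\end{gather*}
Put $E=e^{-\delta(b+b')/2}$. Since $2+2|p|^2=|1+p|^2+|1-p|^2$, we obtain
\begin{equation}\label{eq:dform}
d\big(E(\eta+\eta')\big)=E\Big(\frac{1-\delta}2|1+p|^2+\frac12|1-p|^2-\Big(1-\frac\delta2\Big)|q|^2\Big)dA.
\end{equation}

Let $\Psi=\int E\,d\mu$, and let $\Av[\,\cdot\,]=\Psi^{-1}\int(\,\cdot\,)E\,d\mu$ denote the average over $\xi$. By \eqref{eq:PS}, the function $\Psi$ and the following objects descend to $S_L$:
$$P=\tfrac12\re\Av[(1+p)\omega],\qquad Q=\tfrac12\re\Av[q\bar\omega],\qquad m=\tfrac12\Av|1+p|.$$
They satisfy $|P|\leq m$ and $|Q|\leq|q|/2$. As $\omega$ has type $(1,0)$,
$$d\log\Psi=-\delta(P+Q),\qquad\Av[\eta+\eta']=2*(P-Q).$$
We apply Stokes' formula to $\psi^2\Psi^{-1}\int E(\eta+\eta')\,d\mu$. With \eqref{eq:dform} this gives
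\begin{multline}\label{eq:stokes}
\int\psi^2\Big(\frac{1-\delta}2\Av|1+p|^2+\frac12\Av|1-p|^2+2\delta|P|^2\Big)\\
=\int\psi^2\Big(\Big(1-\frac\delta2\Big)|q|^2+2\delta|Q|^2\Big)-4\int\psi\,d\psi\cdot(P-Q).
\end{multline}

By Jensen's inequality, $\Av|1+p|^2\geq4m^2$ and $\Av|1-p|^2\geq\Av(2-|1+p|)^2\geq4(1-m)^2$. Using $m\geq|P|$, the bracket on the left of \eqref{eq:stokes} is at least
$$(1-\delta)\big(m^2+2(1-m)^2\big)+(1+\delta)|P|^2\geq\tfrac23(1-\delta)+|P|^2.$$
The right-hand side is at most
$$\int\big(\psi^2|q|^2+4|\psi||d\psi||P|+2|\psi||d\psi||q|\big)\leq\int\big(\psi^2|P|^2+5|d\psi|^2+2\psi^2|q|^2\big).$$
Hence $\frac23(1-\delta)\int\psi^2\leq5\int(|d\psi|^2+|\bar\partial F|^2\psi^2)$.
\end{proof}

\subsection{Test functions on the left surface}

\begin{lemma}\label{le:test}
If $\lambda_\Sigma\leq1/128$, there is a smooth function $\psi\geq0$, non-zero and supported in $\{\kappa\leq1/4\}$, such that for the metric $h_L$
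$$\int\big(|\nabla\psi|^2+\kappa^2\psi^2\big)\leq C\lambda_\Sigma\int\psi^2.$$
\end{lemma}

\begin{proof}
Let $\phi>0$ be the first eigenfunction on $\Sigma$, of unit $L^2$ norm. Fix a smooth function $\zeta:\R\to[0,1]$ equal to $1$ on $(-\infty,1/8]$ and to $0$ on $[1/4,\infty)$, and set $\psi=\zeta(\kappa)\phi$. By \eqref{eq:der} we have $|\nabla(\zeta(\kappa))|\leq C\kappa$. So for the metric $I$,
$$\int\big(|\nabla\psi|^2+\kappa^2\psi^2\big)\leq C\lambda_\Sigma,\qquad\int\psi^2\geq1-64\int\kappa^2\phi^2\geq\frac12.$$
The metrics $I$ and $h_L$ are uniformly comparable on $\supp\psi$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th:spectral}]
If $\lambda_\Sigma\leq1/128$, we test \eqref{eq:defE} with $F_0$ and the function of Lemma \ref{le:test}. By \eqref{eq:F0} this gives $\En\leq C\lambda_\Sigma$. Otherwise it is enough to show that $\En\leq C$. The surface $S_L$ contains an embedded disc of radius $1/2$. We take $F$ constant on this disc and $\psi$ a fixed bump function supported in it.
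\end{proof}

\section{Geometric background}\label{s:background}

\subsection{Collars}\label{ss:collars}

We refer to \cite[Chapter 4]{Buser}. On a closed hyperbolic surface, the primitive closed geodesics of length at most $1$ are simple and have disjoint collars. The collar of such a geodesic $\alpha$, of length $\ell$, has the metric $dt^2+\varrho^2d\vartheta^2$, where
$$\varrho=\ell\cosh t,\qquad\vartheta\in\R/\Z,\qquad\sinh|t|\leq1/\sinh(\ell/2).$$
On the boundary of the collar, $\varrho\geq2$. Each half of the collar has area between $3/2$ and $2$, and modulus at least $c/\ell$. The first and second covariant derivatives of $\varrho$ are bounded by $\varrho$ in operator norm.

Let $T(\alpha,r)$ be the part of the collar where $\varrho\leq r$. Its area is at most $2r$. A closed curve of length $l\leq1$ homotopic to $\alpha$ lies in $T(\alpha,2l)$. Indeed, a point at distance $t$ from the axis is displaced by an amount $d$ with $\sinh(d/2)=\cosh t\,\sinh(\ell/2)$.

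\subsection{The Weil--Petersson metric}\label{ss:WP}

The Weil--Petersson norm of a tangent vector is the least $L^2$ norm, for the hyperbolic area, of a Beltrami differential representing it. We use the following results.

\begin{enumerate}
\item A smooth path in $\Teich(S)$ lifts, from any initial metric, to a path of hyperbolic metrics $m_t$ such that $k_t=\dot m_t$ is the real part of a holomorphic quadratic differential. The area form is constant along the lift, and the speed is $\frac12\big\||k_t|\big\|_{L^2}$ \cite{Tromba}.
\item The completion of $\Teich(S)$ is $\Tbar(S)$ \cite{Masur,WolpertBook}. Its topology is given by Fenchel--Nielsen coordinates, in which lengths may vanish and the corresponding twists are then forgotten. Length functions extend continuously, with values in $[0,\infty]$. They are infinite on the curves that cross a node.
\item For a simple closed curve $\alpha$, the gradient of $\sqrt{\ell_\alpha}$ has norm at most $C$ wherever $\ell_\alpha\leq1$ \cite{WolpertLength}.
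\item If two marked complete hyperbolic metrics of finite area on a surface satisfy $\ell_1(\gamma)\leq\ell_2(\gamma)$ for all $\gamma$, then they are isotopic \cite[Theorem 3.1]{Thurston}.
\end{enumerate}

The next lemma is a version of S.~Wolpert's theorem that pinching paths have finite length \cite{WolpertPinch}.

\begin{lemma}\label{le:pinch}
Let $W$ be a subsurface, and let $W_1\subset W$ be the compact surface obtained by removing an open annulus at each end. Suppose that two conformal structures $X,Y$ on $S$ coincide on $W_1$. Suppose also that the boundary curves of $W_1$ bound disjoint annuli $A_j\subset W_1$, of moduli $\mathsf m_j$. Then $X$ and $Y$ lie within distance $C\big(\sum1/\mathsf m_j\big)^{1/2}$ of two points of $\Tbar(S)$ that agree on $W$.
\end{lemma}

\begin{proof}
Identify $A_j$ with the flat cylinder $[0,\mathsf m_j]\times\R/\Z$, and stretch all these cylinders to length $e^t\mathsf m_j$. This defines paths $X_t$ and $Y_t$, for $t\geq0$.

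On a cylinder of length $\mathsf m$, the tangent vector is represented by the constant Beltrami differential $1/2$. The mean of a holomorphic function over the circles of the cylinder is constant. So the differential equal to $1$ on the middle half, and to $0$ elsewhere, represents the same vector. The middle half has area $2\pi/\mathsf m$ for the Poincar\'e metric of the cylinder. By the Schwarz lemma, it has at most this area in the surface. The squared speed of both paths is therefore at most $2\pi e^{-t}\sum1/\mathsf m_j$. They converge to points $X_\infty,Y_\infty$ within the stated distance, at which the boundary curves of $W$ are nodes.

Let $Z$ be the punctured surface obtained from $W_1$ by replacing each $A_j$ with a half-infinite cylinder. Every compact subset of $Z$ embeds conformally in $X_t$ for large $t$. The Schwarz lemma, applied to an exhaustion of $Z$, gives $\ell_{X_\infty}(\gamma)\leq\ell_Z(\gamma)$ for every closed curve $\gamma$ in $W$. These lengths are finite, so $X_\infty$ has no node inside $W$. By (4), the restriction of $X_\infty$ to $W$ is $Z$. The same holds for $Y_\infty$.
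\end{proof}

\subsection{Example: Dehn twists on a chain}\label{ss:example}

\begin{proposition}\label{pr:chain}
For every $g\geq2$ and $\varepsilon\in(0,1]$ there are manifolds $M$, with $d_{Th}(S_L,S_R)$ arbitrarily large, such that
$$\sys(M)=\varepsilon,\qquad D(M)^2\geq c\,\varepsilon,\qquad1-\delta(M)\leq C\varepsilon/g^2.$$
\end{proposition}

\begin{proof}
Take a surface of genus $2$ whose systole is a non-separating curve of length $\varepsilon$, and cut it along that curve. Glue $g-1$ copies $B_1,\dots,B_{g-1}$ of the result in a cycle, so as to form a cyclic cover $S_L$, of genus $g$. Let $\alpha$ be the curve joining $B_{g-1}$ to $B_1$, and let $S_R$ be the image of $S_L$ under a high power of the Dehn twist about $\alpha$. Then $\sys(M)=\varepsilon$.

By (3), every surface in the ball of radius $c\sqrt\varepsilon$ about $S_L$ has systole at least $\varepsilon/2$. This ball contains no noded surface. It is relatively compact in $\Teich(S)$, because the Weil--Petersson and Teichm\"uller metrics are comparable on a thick part. So it does not contain $S_R$ if the power is high, and $D(M)\geq c\sqrt\varepsilon$.

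Choose $F$ isometric outside a thin neighbourhood of $\alpha$, and let $\psi=0$ on that neighbourhood. On $B_i$, outside the collars of the gluing curves, let $\psi=\min\{i,g-i\}$. Interpolate linearly in the flat coordinate of the collars. Then $\int|\nabla\psi|^2\leq Cg\varepsilon$ and $\int\psi^2\geq cg^3$. Proposition \ref{pr:stokes} gives the last inequality.
\end{proof}

\section{Isolation theorem}\label{s:isolation}

\begin{theorem}\label{th:isolation}
Every GHMC AdS manifold satisfies
$$c\,\inf_W\frac{\min\{1,d_W(M)^2\}}{|\chi(W)|^2}\ \leq\ 1-\delta(M)\ \leq\ C\,\inf_W\frac{d_W(M)^2}{|\chi(W)|}.$$
In particular $\ c\,g^{-2}\min\{1,D(M)^2\}\leq 1-\delta(M)\leq C\,D(M)^2$.
\end{theorem}

The second assertion follows from the first, since $1\leq|\chi(W)|\leq2g$.

\subsection{Proof of the upper bound}

Let $X,Y\in\Tbar(S)$ agree on $W$, and put $d=d_{WP}(S_L,X)+d_{WP}(S_R,Y)$. We must show that $1-\delta\leq Cd^2/|\chi(W)|$. We may assume that $d\leq\frac14\sqrt{2\pi|\chi(W)|}$, since the inequality is trivial otherwise.

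Choose Fenchel--Nielsen coordinates for $X$ and $Y$ that are the same on $W$, and open every node to a geodesic of length $\varepsilon$. We get $X_\varepsilon\to X$ and $Y_\varepsilon\to Y$ in which the two copies of $W$ are isometric. Represent these surfaces by metrics $m_0,m_0'$ on $S$ that coincide at all points of $W$ at distance at least $1$ from $\partial W$. Let $\psi_0=\min\{1,(\operatorname{dist}(\cdot,\partial W)-1)_+\}$ on $W$, and $\psi_0=0$ elsewhere. If $W=S$, this means $\psi_0=1$. As $\varepsilon\to0$,
$$\int|\nabla\psi_0|^2\to0,\qquad\int\psi_0^2\to2\pi|\chi(W)|.$$

Join $X_\varepsilon$ to $S_L$, and $Y_\varepsilon$ to $S_R$, by paths of total length $d+o(1)$. Lift them as in (1) to paths $m_t,m_t'$, for $t\in[0,1]$, with derivatives $k_t,k_t'$. Define the Lipschitz function
$$v=\int_0^1\big(|k_t|_{m_t}+|k_t'|_{m_t'}\big)\,dt,\qquad\text{and let}\quad U=\supp\psi_0\cap\{v\leq1\}.$$
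On $\supp\psi_0$, all the metrics $m_t,m_t'$ have the same area form, and any two of them differ by a factor at most $e^v$. In particular they are uniformly comparable on $U$.

Integrating \eqref{eq:bochner} with $K=-1$ gives $\int|\nabla|k_t||^2=\int|k_t|^2$ for the metric $m_t$, and likewise for $k_t'$. By Minkowski's inequality,
$$\|v\|_{L^2(\supp\psi_0)}\leq2d+o(1),\qquad\|\nabla v\|_{L^2(U)}\leq Cd+o(1).$$
The identity $F:(S,m_1)\to(S,m_1')$ satisfies $|\bar\partial F|\leq\sinh(v/2)\leq v$ on $U$. The function $\psi=\psi_0\,(1-v)_+$ is supported in $U$, so for the metric $m_1$
$$\int\big(|\nabla\psi|^2+|\bar\partial F|^2\psi^2\big)\leq Cd^2+o(1),\qquad\|\psi\|_{L^2}\geq\|\psi_0\|_{L^2}-\|\psi_0v\|_{L^2}\geq\tfrac12\sqrt{2\pi|\chi(W)|}-o(1).$$
We apply Proposition \ref{pr:stokes} and let $\varepsilon\to0$. \qed

\subsection{Proof of the lower bound}\label{ss:lower}

If $\delta=1$, then $S_L=S_R$ and there is nothing to prove. If $1-\delta\geq c/g^2$, the choice $W=S$ proves the inequality. We therefore assume that $g^2(1-\delta)$ is positive and smaller than a suitable universal constant. We will find $W$ with $d_W(M)^2\leq C|\chi(W)|^2(1-\delta)$.

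Lengths, areas and collars refer to $h_L$ unless stated otherwise. By Proposition \ref{pr:sub} and Lemma \ref{le:test}, there is a smooth non-zero $\psi\geq0$, supported in $\{\kappa\leq1/4\}$, with
$$\int\big(|\nabla\psi|^2+\kappa^2\psi^2\big)\leq\lambda\int\psi^2,\qquad\lambda=C(1-\delta).$$

\paragraph{Step 1: a range of levels.}
For $t>0$ put
$$A(t)=\Area\{\psi\geq t\},\qquad e(t)=t^{-2}\int_{\{t/2\leq\psi\leq t\}}|\nabla\psi|^2+\int_{\{\psi\geq t/2\}}\kappa^2.$$
By Fubini's theorem, $\int_0^\infty A(t)\,t\,dt=\frac12\int\psi^2$ and $\int_0^\infty e(t)\,t\,dt\leq2\lambda\int\psi^2$. Hence
$$\int_0^\infty\big(A(t/2)+e(t)/\lambda\big)\,t\,dt\leq8\int_0^\infty A(t)\,t\,dt.$$
So there is $t$ with $A(t)>0$ and $A(t/2)+e(t)/\lambda\leq8A(t)$. We rescale $\psi$ so that $t=2$, and write $A=A(2)$. Then
\begin{equation}\label{eq:levels}
\Area\{\psi\geq1\}\leq8A,\qquad\int_{\{1\leq\psi\leq2\}}|\nabla\psi|^2+\int_{\{\psi\geq1\}}\kappa^2\leq32\lambda A.
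\end{equation}
Set $\varepsilon=10^5\lambda A^2$. As $A\leq4\pi g$, we have $\varepsilon\leq Cg^2(1-\delta)$. We may thus assume that $\varepsilon$ and $\lambda$ are smaller than any given universal constant.

\paragraph{Step 2: a short level set.}
Let $\mathcal S$ be the set of primitive closed geodesics of length at most $1$ whose collar meets $\{\psi\geq1\}$ in a set of area at least $1$. By \eqref{eq:levels}, $\Card\mathcal S\leq8A$. Define a weight $w$ by
$$w=\varepsilon^{-1/2}+\frac1{\max\{\varrho,\varepsilon\}}\ \text{ on the collars of the curves of }\mathcal S,\qquad w=\varepsilon^{-1/2}\ \text{ elsewhere}.$$
Since $\Area T(\alpha,r)\leq2r$, the integral of $\max\{\varrho,\varepsilon\}^{-2}$ over a collar is at most $4/\varepsilon$. Thus $\int_{\{\psi\geq1\}}w^2\leq80A/\varepsilon$. The coarea formula and the Cauchy--Schwarz inequality give
$$\int_1^2\Big(\int_{\{\psi=t\}}w\Big)dt\leq\big(32\lambda A\cdot80A/\varepsilon\big)^{1/2}<\frac14.$$
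Choose a regular value $t\in(1,2)$ such that $\Omega=\{\psi\geq t\}$ satisfies $\int_{\partial\Omega}w<1/4$. In particular $\partial\Omega$ has total length at most $\sqrt\varepsilon$.

Let $\sigma$ be the geodesic multicurve formed by the representatives of the essential components of $\partial\Omega$. For $\alpha\in\sigma$, let $r_\alpha$ be the total length of the components homotopic to $\alpha$. A component of length $l$ homotopic to a curve $\alpha\in\mathcal S$ lies in $T(\alpha,2l)$. Its weighted length is therefore at least $\min\{1/2,l/\varepsilon\}$. As this weighted length is less than $1/4$, it is at least $l/\varepsilon$. Hence
\begin{equation}\label{eq:short}
\sum_{\alpha\in\sigma\cap\mathcal S}r_\alpha\leq\varepsilon.
\end{equation}

\paragraph{Step 3: the subsurface.}
The essential components of $\partial\Omega$ lie in $T=\bigcup_{\alpha\in\sigma}T(\alpha,2r_\alpha)$, and $\Area T\leq4\sqrt\varepsilon$. Each other component bounds a closed disc, which lifts to $\Hyp^2$. Let $H$ be the union of these discs. By the isoperimetric inequality, $\Area H\leq\varepsilon$. Every point of $H$ is within distance $\sqrt\varepsilon$ of $\partial\Omega$.

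Consider $\mathbf 1_\Omega(x)$ plus the number of these discs containing $x$. The parity of this integer does not change when $x$ crosses an inessential component of $\partial\Omega$. Off these curves, it is therefore constant on each component of $S\setminus T$. Let $W_0$ be the union of the components on which it is odd, and $W$ the union of the corresponding components of $S\setminus\sigma$. Then
$$W_0\subset\Omega\cup H,\qquad\Omega\subset W_0\cup T\cup H.$$
We have $\Area(T\cup H)\leq5\sqrt\varepsilon\leq\frac12\min\{1,A\}$, and $\Area\Omega\geq A$. So $W$ is non-empty and
\begin{equation}\label{eq:chi}
2\pi|\chi(W)|=\Area W\geq A/2.
\end{equation}

If $\alpha\in\sigma$ is a boundary curve of $W$, one half of its collar lies in $\Omega\cup T\cup H$. That half has area at least $3/2$, so $\alpha\in\mathcal S$. By \eqref{eq:short},
\begin{equation}\label{eq:boundary}
\sum_{\alpha\subset\partial W}r_\alpha\leq\varepsilon.
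\end{equation}

Finally, $\kappa\leq1/4$ on $\Omega$. By \eqref{eq:der}, the $h_L$-gradient of $\kappa$ is uniformly bounded on $\{\kappa\leq1/2\}$. Since $\varepsilon$ is small, it follows that $\kappa\leq1/3$ on $H$. With \eqref{eq:levels} we obtain
\begin{equation}\label{eq:kappa}
\kappa\leq\tfrac13\ \text{ on }W_0,\qquad\int_{W_0}\kappa^2\leq32\lambda A+\varepsilon.
\end{equation}

\paragraph{Step 4: making the two metrics equal.}
Let $W_1$ be the complement in $W$ of the interiors of the tubes $T(\alpha,4r_\alpha)$. Choose a smooth $\zeta:S\to[0,1]$, equal to $1$ on $W_1$ and supported in $W_0$, which in the remaining annuli is a fixed function of $\varrho/r_\alpha$. By Section \ref{ss:collars}, its first two derivatives are uniformly bounded for $h_L$. By \eqref{eq:der} and \eqref{eq:kappa}, they are also uniformly bounded for $I$. For $t\in[0,1]$ set
$$m_t=I\big((1+u_tJB)\cdot,(1+u_tJB)\cdot\big),\qquad u_t=2t\zeta-1.$$
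Then $m_0=h_R$, and $m_1=h_L$ on $W_1$.

Outside $\supp\zeta$ the metric $m_t$ is hyperbolic. On $W_0$, the operator $1+u_tJB$ has eigenvalues in $[2/3,4/3]$ and two bounded derivatives. So the curvature $K_t$ of $m_t$ is at least $-C$ everywhere. Let $e^{2\varphi}m_t$ be the hyperbolic metric conformal to $m_t$. At a maximum of $\varphi$, the equation $e^{2\varphi}=\Delta\varphi-K_t$ gives $e^{2\varphi}\leq C$.

The tangent vector to the path $m_t$ is represented by a Beltrami differential supported in $W_0$, of modulus at most $C\kappa$. Hence the conformal class $Y$ of $m_1$ satisfies
\begin{equation}\label{eq:deform}
d_{WP}(S_R,Y)^2\leq C\int_{W_0}\kappa^2.
\end{equation}

\paragraph{Step 5: pinching.}
The structures $S_L$ and $Y$ coincide on $W_1$. Each boundary curve of $W_1$ bounds an annulus $\{4r_\alpha\leq\varrho\leq8r_\alpha\}$ in $W_1$, of modulus
$$\int\frac{dt}\varrho\geq\int_{4r_\alpha}^{8r_\alpha}\frac{d\varrho}{\varrho^2}=\frac1{8r_\alpha}.$$
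Each $\alpha$ gives at most two such annuli. By \eqref{eq:boundary} and Lemma \ref{le:pinch}, $S_L$ and $Y$ lie within $C\sqrt\varepsilon$ of two points that agree on $W$. Combining this with \eqref{eq:deform}, \eqref{eq:kappa} and \eqref{eq:chi},
$$d_W(M)^2\leq C(\varepsilon+\lambda A)\leq C\lambda|\chi(W)|^2.$$
This completes the proof of Theorem \ref{th:isolation}. \qed

\subsection{Near the Fuchsian locus}

\begin{theorem}\label{th:diagonal}
Let $s=\min\{1,\sys(M)\}$. If $1-\delta(M)\leq c\,s/g^2$, then
$$c\,\frac{d_{WP}(S_L,S_R)^2}{g}\leq1-\delta(M)\leq C\,\frac{d_{WP}(S_L,S_R)^2}{g},\qquad d_{Th}(S_L,S_R)^2\leq C\,\frac{g\,(1-\delta(M))}{s}.$$
\end{theorem}

\begin{proof}
The upper bound on $1-\delta$ is the case $W=S$ of Theorem \ref{th:isolation}. For the rest, assume $\delta<1$ and keep the notation of Section \ref{ss:lower}. By hypothesis, $\varepsilon/s$ is smaller than any given universal constant.

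Suppose that $W$ has a boundary curve $\alpha$. A circle $\{\varrho=4r_\alpha\}$ lies in $W_0$, where $h_R\leq4h_L$. Then $\sys(M)\leq6r_\alpha\leq6\varepsilon$, a contradiction. So $W_0=S=\Omega\cup H$, and $\kappa\leq1/3$ everywhere. In particular the systole of $S_L$ is at least $2s/3$.

By \eqref{eq:bochner}, $\Delta_I\kappa^2\geq-4\kappa^2$. The mean value inequality on $\widetilde\Sigma$ bounds $\kappa^2(x)$ by $C$ times the integral of $\kappa^2$ over the unit ball about $x$. By the Margulis lemma, this ball covers each point of $S$ at most $C/s$ times. Thus
$$\sup\kappa^2\leq\frac Cs\int_S\kappa^2,\qquad\int_S\kappa^2\leq\int_\Omega\kappa^2+\Area(H)\sup\kappa^2\leq32\lambda A+\frac{C\varepsilon}s\int_S\kappa^2.$$
We absorb the last term and get $\int_S\kappa^2\leq Cg(1-\delta)$. In Step 4 we now have $\zeta=1$ and $Y=S_L$, so \eqref{eq:deform} gives $d_{WP}(S_L,S_R)^2\leq Cg(1-\delta)$. The singular values of $F_0$ give
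$$d_{Th}(S_L,S_R)\leq\sup\log\frac{1+\kappa}{1-\kappa}\leq C\sup\kappa,$$
which proves the last inequality.
\end{proof}

\begin{corollary}\label{cor:sequences}
Fix $S$, and let $M_n$ have parameters $(S_n,S_n')$.
\begin{enumerate}
\item $\delta(M_n)\to1$ if and only if $D(M_n)\to0$.
\item If $1-\delta(M_n)=o(\min\{1,\sys(M_n)\})$, then $d_{Th}(S_n,S_n')\to0$.
\item If $\sys(M_n)$ is bounded below, then $\delta(M_n)\to1$ if and only if $d_{Th}(S_n,S_n')\to0$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first two assertions follow from Theorems \ref{th:isolation} and \ref{th:diagonal}. The third follows from the second and from the inequality $\delta\geq e^{-d_{Th}}$, which holds because $\ell_M\leq e^{d_{Th}}\ell_L$.
\end{proof}

\subsection{Optimality}\label{ss:sharp}

The manifolds of Proposition \ref{pr:chain} have $d_W(M)^2\geq c\varepsilon$ for every $W$. They are therefore arbitrarily far from the diagonal for $d_{Th}$ while satisfying $1-\delta\leq C\varepsilon/g^2$, and we conclude the following. For $\varepsilon$ small, $D(M)\leq C\sqrt{g\varepsilon}$ is not what limits the estimate: the lower bounds of Theorem \ref{th:isolation} are both at least $c\varepsilon/g^2$, so both are attained up to a universal factor. The threshold in Theorem \ref{th:diagonal} has the optimal order, and $o$ cannot be replaced by $O$ in Corollary \ref{cor:sequences}.

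The upper bound $C\inf_Wd_W^2/|\chi(W)|$ is attained up to a universal factor whenever Theorem \ref{th:diagonal} applies.

It remains to consider the bound $CD^2$. Let $X$ and $Y$ have a single common node, cutting off a one-holed torus $W$. Suppose that they agree on $W$ but not on its complement, and let $(S_L,S_R)$ tend to $(X,Y)$. Then $d_W(M)\to0$. Surfaces close to $X$ have no other node, and some curve in the complement of $W$ has different lengths on $X$ and $Y$. So $d_{W'}(M)$ is bounded below, uniformly over $W'\neq W$. Since $|\chi(W)|=1$, Theorem \ref{th:isolation} eventually gives
$$c\,D(M)^2\leq1-\delta(M)\leq C\,D(M)^2,$$
in every genus. In this example $\delta(M)\to1$ although $d_{WP}(S_L,S_R)$ stays bounded below. Proper subsurfaces are therefore necessary in the definition of $D(M)$.

\end{document}
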